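\documentclass[11pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{named}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\eop}{\hfill$\spadesuit$\par\medskip}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Full}{\mbox{\rm F{\scriptsize ULL}}}
\newcommand{\Zero}{\mbox{\rm Z{\scriptsize ERO}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A note on the divergence theorem for simultaneous \\
approximation on planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
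Let $\cS_2(\psi_1,\psi_2)$ be the set of points in the plane that are
simultaneously $(\psi_1,\psi_2)$--approximable. Beresnevich and Velani
proved that this set contains almost every point of a $C^{(3)}$
non-degenerate curve whenever $\sum\psi_1(q)\psi_2(q)$ diverges. We give
a short proof whose only arithmetic input is Minkowski's linear forms
theorem. In place of ubiquity and quantitative non-divergence, it uses
the fact that the bounded gaps of a compact subset of the line have
finite total length. Curvature plays no role, and the result holds for
every $C^{(2)}$ curve whose tangent is almost nowhere horizontal or
vertical. For equal approximating functions, a shorter form of the
argument applies to every $C^{(2)}$ submanifold of $\R^n$ of positive
dimension.
\end{abstract}

\section{Introduction}

\subsection{Background: weighted simultaneous approximation}

By an \emph{approximating function} we mean a non-increasing function
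$\psi:\N\to(0,\infty)$. Write $\|y\|$ for the distance from $y\in\R$ to
the nearest integer. For approximating functions $\psi_1,\dots,\psi_n$,
the set $\cS_n(\psi_1,\dots,\psi_n)$ consists of those
$(y_1,\dots,y_n)\in\R^n$ for which the system
$$
\|qy_i\|<\psi_i(q)\qquad(1\le i\le n)
$$
has infinitely many solutions $q\in\N$. Its Lebesgue measure is given by
Khintchine's theorem \cite{Kh}; see \cite{Ga} for unequal functions. A
set is `full' if its complement is null.

\begin{named}{Theorem K (1926).}
For any approximating functions $\psi_1,\dots,\psi_n$,
$$
|\cS_n(\psi_1,\dots,\psi_n)|_{\R^n}=
\begin{cases}
\Zero & \text{\rm if }\ \sum\psi_1(q)\cdots\psi_n(q)<\infty,\\[1ex]
\Full & \text{\rm if }\ \sum\psi_1(q)\cdots\psi_n(q)=\infty.
\end{cases}
$$
\end{named}

\subsection{Approximation restricted to curves and manifolds}

Theorem K says nothing about a submanifold $\cM$ of lower dimension, on
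which one works with the induced measure $|\cdot|_{\cM}$. A planar curve
parameterized by $(f_1,f_2)$ is \emph{non-degenerate at} $u$ if, for some
$l$, the parameterization is $C^{(l)}$ near $u$ and its derivatives of
orders $1,\dots,l$ at $u$ span $\R^2$. The curve is \emph{non-degenerate}
if this holds for almost every $u$. Our subject is the following result
of Beresnevich \& Velani \cite[Theorem 1]{BV}.

\begin{named}{Theorem BV (2007).}
For any $C^{(3)}$ non-degenerate planar curve $\cC$ and any approximating
functions $\psi_1,\psi_2$,
\begin{equation}\label{main}
|\cC\cap\cS_2(\psi_1,\psi_2)|_{\cC}=\Full
\qquad\text{\rm if}\qquad\sum_{q=1}^\infty\psi_1(q)\psi_2(q)=\infty .
\end{equation}
\end{named}

The case $\psi_1=\psi_2$ is due to Beresnevich, Dickinson \& Velani
\cite{BDV}, and the convergence counterpart to Badziahin \& Levesley
\cite{BL}. The proof in \cite{BV} draws on three substantial results.
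The first is the theorem of \cite{BDV} that the rational points near
$\cC$ form a ubiquitous system, which rests on the quantitative
non-divergence estimate of Bernik, Kleinbock \& Margulis \cite{BKM}. The
second converts ubiquity into full measure by way of quasi-independence.
The third is Schmidt's theorem \cite{Sch64} that $\cC$ is extremal.

Later treatments retain the first two ingredients. Beresnevich \& Zorin
\cite{BZ} reduce the smoothness needed for ubiquity by proving an
explicit form of the estimate of \cite{BKM}. Beresnevich, Datta \& Yang
\cite{BDY} extend Theorem BV to all non-degenerate manifolds, using a
variant of that estimate together with ubiquity for rectangles. For
equal approximating functions the extension was obtained earlier in
\cite{B12} and \cite{BD}.

Less is known for degenerate manifolds. For equal approximating
functions it has been conjectured that the divergence half of Theorem K
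holds on every affine subspace of positive dimension; see Ram\'{\i}rez,
Simmons \& S\"uess \cite{RSS}. Huang \cite{Hu} settles this except at one
critical value of the Diophantine exponent of the subspace.

\subsection{Statement of results}

We prove Theorem BV without any of the three results just listed, and
in a stronger form.

\begin{theorem}\label{t1}
Let $\cC$ be a $C^{(2)}$ planar curve whose tangent at almost every
point is parallel to neither coordinate axis. Then {\rm(\ref{main})}
holds for all approximating functions $\psi_1,\psi_2$.
\end{theorem}

To see that this contains Theorem BV, suppose that $(f_1,f_2)$ is
non-degenerate at $u$. Each $f_i$ has a non-zero derivative of some
positive order at $u$, so by Taylor's formula $f_1'f_2'\ne0$ on a
punctured neighbourhood of $u$. Thus $f_1'f_2'$ vanishes at only
countably many non-degenerate points. Some condition on the tangent is
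necessary: if $\psi_1(q)=1/(4q)$ and $\psi_2(q)=1$, then
$\cS_2(\psi_1,\psi_2)$ misses the line $y_1=\sqrt2$.

With equal approximating functions one step of the proof can be omitted,
and what remains works in every dimension. In particular, it proves the
conjecture on affine subspaces.

\begin{theorem}\label{t2}
Let $\cM$ be a $C^{(2)}$ submanifold of $\R^n$ of positive dimension and
let $\psi$ be an approximating function. Then
$$
|\cM\cap\cS_n(\psi,\dots,\psi)|_{\cM}=\Full
\qquad\text{\rm if}\qquad\sum_{q=1}^\infty\psi(q)^n=\infty .
$$
\end{theorem}

\noindent{\em The method. \ }
Let $F$ be a compact set of parameters at which approximation fails.
Near each point of $F$, Minkowski's theorem supplies a rational point
close to the curve with denominator $q\le Q$, and this rational point
forces a gap in $F$. The earlier proofs use non-divergence to ensure
that $q$ is usually comparable to $Q$. We accept every $q\le Q$ and
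charge each point of $F$ to the gap that it is near. If $F$ had positive
measure, the total length of its bounded gaps would then be infinite.
When $\psi_1\ne\psi_2$, we first improve the fractions of small
denominator by taking mediants, so that no gap is charged too often.

\medskip

\noindent{\em Related ideas. \ }
The use of Minkowski's theorem along the tangent line comes from
\cite{BDV}. Beresnevich, Lee, Vaughan \& Velani \cite{BLVV} observed that
it gives a Dirichlet type theorem on any $C^{(2)}$ manifold, and deduced
lower bounds for Hausdorff dimension. The closest work in spirit is that
of Koivusalo \& Ward \cite{KW}. They use this Dirichlet type theorem to
find holes in the set of $\ve$--badly approximable points on a manifold,
and bound its packing dimension through mean porosity. Measuring a
compact set by its complementary intervals is a classical device
\cite{BT}, and the first half of Lemma~\ref{mediants} resembles
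Sprind\v{z}uk's method of essential and inessential domains \cite{Sp}.
The reduction to $\psi_1\le\psi_2$ is taken from \cite{BV}. What appears
to be new is the summation over gaps in Lemma~\ref{gaps}, and its
combination with mediants, as a route to a Khintchine type theorem.

\section{Preliminaries}

From now on $I$ is a compact interval of length one and $|X|$ is the
Lebesgue measure of $X\subset\R$. A \emph{pair} is a vector
$\bv=(q,p)\in\N\times\Z$. We call $q$ its \emph{denominator} and write
$$
\xi_x(\bv):=qx-p .
$$
The only result that we quote is Minkowski's linear forms theorem
\cite[Chapter II]{Sch80}.

\begin{named}{Theorem M.}
Let $L_0,\dots,L_n$ be real linear forms in $n+1$ variables with
determinant $\pm1$, and let $c_0,\dots,c_n$ be positive numbers with
$c_0\cdots c_n\ge1$. Then some non-zero integer vector satisfies
$|L_0|\le c_0$ and $|L_i|<c_i$ for $1\le i\le n$.
\end{named}

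In each application $L_0$ is the first variable, the system is
triangular with diagonal entries $\pm1$, and $c_1,\dots,c_n\le1$. The
first coordinate of the solution is then non-zero, and we take it to be
positive.

\subsection{A choice of scales}

\begin{lemma}\label{scales}
Let $\psi$ be an approximating function with $\sum\psi(q)=\infty$ and
$q\psi(q)\le1$ for all $q$. Then there are powers of four
$4\le Q_1<Q_2<\cdots$ such that, with $\kappa_j:=Q_j\psi(Q_j)$,
\begin{equation}\label{sc}
\psi(Q_{j+1})\le\tfrac12\psi(Q_j),\qquad
\kappa_j\ge(\log Q_j)^{-2},\qquad
\sum_{j=1}^\infty\kappa_j=\infty .
\end{equation}
\end{lemma}

\pf
Put $u_t:=4^t\psi(4^t)\le1$ for $t\ge1$. By monotonicity,
$\sum u_t=\infty$. Let $D$ be the set of $t$ with
$\psi(4^{t+1})\le\frac12\psi(4^t)$. If $t\notin D$ then
$u_t<\frac12u_{t+1}$, so for every $N$
$$
\sum_{t\le N}u_t\ \le\ \sum_{t\in D}u_t+\frac12\sum_{t\le N}u_t+\frac12 .
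$$
Hence $\sum_{t\in D}u_t=\infty$. This remains true when the $t$ with
$u_t<t^{-2}$ are removed from $D$. Take the $Q_j$ to be the numbers
$4^t$ for the remaining $t$.
\eop

We adopt the convention that $Q_i=0$ for $i\le0$.

\subsection{The gaps of a compact set}

Let $F\subset I$ be non-empty and compact, let $\varphi\le1$ be an
approximating function, and let $Q_1<Q_2<\cdots$ be powers of four. Call
a pair $(q,p)$ \emph{free} if $|qy-p|\ge\varphi(q)$ for all $y\in F$. For
$i\ge1$ and $T>0$, put
$$
F_i(T):=\big\{x\in F:\ |qx-p|\le T\varphi(q)\text{ for some free pair }
(q,p)\text{ with }Q_{i-1}<q\le Q_i\big\}.
$$

\begin{lemma}\label{gaps}
There are numbers $\sigma_i\ge0$ with $\sum\sigma_i<\infty$ such that
$|F_i(T)|\le T\sigma_i$ for all $i\ge1$ and all $T>0$.
\end{lemma}

\pf
A \emph{gap} is a component $H$ of $\R\setminus F$. Two gaps are
unbounded and the others lie in $I$, so $\sum_H\min\{|H|,1\}\le3$. If
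$(q,p)$ is free, then the open interval with centre $p/q$ and radius
$\varphi(q)/q$ lies in a gap. Let $\rho_i(H)$ be the largest radius of
such an interval in $H$ with $Q_{i-1}<q\le Q_i$, or zero if there is
none. Each point of $F_i(T)$ lies outside some gap $H$ but within
$T\rho_i(H)$ of it. Therefore
$$
|F_i(T)|\le T\sigma_i,\qquad\text{where}\quad
\sigma_i:=2\sum_H\rho_i(H).
$$
Fix $H$ and let $l$ be the first index, if any, with $\rho_l(H)>0$. Then
$\rho_l(H)\le\min\{|H|,1\}$. For $i>l$, the monotonicity of $\varphi$
gives
$$
\rho_i(H)\ \le\ \frac{\varphi(Q_{i-1})}{Q_{i-1}}
\ \le\ 4^{l+1-i}\,\frac{\varphi(Q_l)}{Q_l}\ \le\ 4^{l+1-i}\rho_l(H).
$$
Thus $\sum_i\rho_i(H)\le3\min\{|H|,1\}$, and summing over $H$ gives
$\sum\sigma_i\le18$.
\eop

\subsection{Mediants}

Most points that lie close to a set of fractions are fairly close to it
on both sides. A weighted mediant then gives a better approximation.

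\begin{lemma}\label{mediants}
Let $S$ be a set of pairs with bounded denominators. Let $K,M\ge1$ and
$0<\theta\le1/M$, and put
$X:=\{x\in I:|\xi_x(\bv)|\le\theta\text{ for some }\bv\in S\}$. For every
$x\in X$ outside a set of measure at most $8/M$, there are $\bv,\bv'\in S$
and integers $a,b\ge0$ with $1\le a+b\le K$ such that
$$
|\xi_x(\bv)|,\ |\xi_x(\bv')|\le M\theta
\qquad\text{and}\qquad
|\xi_x(a\bv+b\bv')|\le 2M\theta/K .
$$
\end{lemma}

\pf
Discard the pairs for which $p/q$ is at distance more than one from
$I$. This leaves $X$ unchanged and makes $S$ finite. The sets
$$
V^-:=\bigcup_{(q,p)\in S}\Big[\frac{p-M\theta}{q},\frac pq\Big],\qquad
V^+:=\bigcup_{(q,p)\in S}\Big[\frac pq,\frac{p+M\theta}{q}\Big]
$$
each have measure at most $4$. If $x\in X\setminus V^-$, then
$p/q<x\le(p+\theta)/q$ for some $(q,p)\in S$. The component $[c,d]$ of
$V^-$ containing $p/q$ has length at least $M\theta/q$, and so
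$d<x\le d+(d-c)/M$. Summing over the components gives
$|X\setminus V^-|\le4/M$. By symmetry, $|X\setminus V^+|\le4/M$.

Now let $x\in V^+\cap V^-$. Choose $\bv,\bv'\in S$ with
$\xi:=\xi_x(\bv)\in[0,M\theta]$ and $\xi':=\xi_x(\bv')\in[-M\theta,0]$,
and write $\xi=\alpha(\xi-\xi')$ with $0\le\alpha\le1$. By Theorem M
there are integers $m,b$ with $1\le m\le K$ and $|m\alpha-b|<1/K$.
Necessarily $0\le b\le m$. With $a:=m-b$ we have
$|a\xi+b\xi'|=|m\alpha-b|\,(\xi-\xi')\le2M\theta/K$.
\eop

\section{Proof of Theorem \ref{t1}}\label{pf1}

{\bf Step 1. \ }{\em Reduction to a compact set.}
Let $\psi_*:=\min\{\psi_1,\psi_2\}$. Since
$\psi_1\psi_2\le\psi_*\psi_2+\psi_1\psi_*$, after interchanging the axes
if necessary we have $\sum\psi_*(q)\psi_2(q)=\infty$. Replacing $\psi_1$
by $\psi_*$ can only shrink $\cS_2(\psi_1,\psi_2)$, so we assume that
$\psi_1\le\psi_2$.

Up to a null set, $\cC$ is a countable union of graphs $y=f(x)$ of
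$C^{(2)}$ functions on compact intervals. Each such $f$ extends to a
$C^{(2)}$ function on $\R$ with $|f'|,|f''|\le C$ for some constant $C$.
Fix $f$ and $I$, and consider the compact set
$$
F:=\big\{x\in I:\text{ no }q\in\N\text{ satisfies both }
\|qx\|<\psi_1(q)\text{ and }\|qf(x)\|<(C+4)\psi_2(q)\big\}.
$$
It suffices to prove that $|F|=0$ whenever $\psi_1\le\psi_2<1$ and
$\sum\psi_1(q)\psi_2(q)=\infty$. Indeed, if $x\in I$ is irrational and
$(x,f(x))\notin\cS_2(\psi_1,\psi_2)$, then for all large $N\in\N$ the
point $x$ lies in the set $F$ defined by $\psi_1/N$ and $\psi_2/N$.
Suppose then, for a contradiction, that $|F|>0$.

\medskip

\noindent{\bf Step 2. \ }{\em Scales and free pairs.}
Put $\psi:=\psi_1\psi_2$. If $Q\psi(Q)>1$ for some $Q\in\N$, then Theorem M
for the forms $q$, $qx-p$, $qf(x)-r$ with bounds $Q$, $\psi_1(Q)$,
$\psi_2(Q)$ shows that $F$ is empty. So Lemma~\ref{scales} applies to
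$\psi$ and provides $Q_j$ and $\kappa_j$. Write
$$
\ve_j:=\psi_1(Q_j),\qquad\delta_j:=\psi_2(Q_j).
$$
Apply Lemma~\ref{gaps} with $\varphi=\psi_1$ to obtain the numbers
$\sigma_i$, and set $\sigma_i:=0$ for $i\le0$. Observe that
\begin{equation}\label{free}
\|qf(p/q)\|\le4\psi_2(q)\quad\Longrightarrow\quad(q,p)\text{ is free.}
\end{equation}
For if such a pair has $|qy-p|<\psi_1(q)$, then
$\|qf(y)\|\le4\psi_2(q)+C|qy-p|<(C+4)\psi_2(q)$, where we take $C>0$,
and so $y\notin F$.

\medskip

\noindent{\bf Step 3. \ }{\em Covering $F$.}
Let $A:=56/|F|$. For a given $j$ and for integers $0\le k<j/2$, put
$$
\theta:=\frac{\ve_j}{\kappa_j}=\frac1{Q_j\delta_j},\qquad M_k:=A\,2^{k/2}.
$$
Since $Q_j\ge4^j$, we have $1\le M_k\le AQ_j^{1/8}$. Also
$\ve_j\le\delta_j$ and $\ve_j\le\psi(Q_j)^{1/2}\le Q_j^{-1/2}$. Hence, by
(\ref{sc}),
$$
(M_k\theta)^2\le A^2Q_j^{-1/4}(\log Q_j)^4\,\delta_j .
$$
So there is $j_0$ such that $M_k\theta\le1$ and
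$2C(M_k\theta)^2\le\delta_j$ whenever $j\ge j_0$ and $0\le k<j/2$. Fix
$j\ge j_0$.

Define a linear form in $\bv=(q,p)$ by
$L_x(\bv):=qf(x)-f'(x)\,\xi_x(\bv)$. By Taylor's formula,
\begin{equation}\label{taylor}
|qf(p/q)-L_x(\bv)|\ \le\ \frac{C\,\xi_x(\bv)^2}{2q}\ \le\ \delta_j
\qquad\text{if}\quad|\xi_x(\bv)|\le2M_k\theta .
\end{equation}
Given $x\in I$, apply Theorem M to the forms $q$, $\xi_x(q,p)$,
$L_x(q,p)-r$ with bounds $Q_j$, $\theta$, $\delta_j$. This gives a pair
with $q\le Q_j$, $|qx-p|\le\theta$ and, by (\ref{taylor}),
$\|qf(p/q)\|\le2\delta_j$. We sort such pairs by denominator, setting
\begin{align*}
S_k&:=\big\{(q,p):\ Q_{j-2k-2}<q\le Q_{j-2k},\ \
\|qf(p/q)\|\le2\delta_j\big\},\\
X_k&:=\big\{x\in I:\ |\xi_x(\bv)|\le\theta\text{ for some }\bv\in S_k\big\}.
\end{align*}
Then the sets $X_k$ with $0\le k<j/2$ cover $I$, and hence $F$.

\medskip

\noindent{\bf Step 4. \ }{\em The measure of $F\cap X_k$.}
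Let $K:=\min\{2^k,\ \delta_{j-k}/\delta_j\}\ge1$. Then
\begin{equation}\label{K}
KQ_{j-2k}\le Q_{j-k},\qquad K\delta_j\le\delta_{j-k},\qquad
\ve_j/K\le2^{-k}\ve_{j-k}.
\end{equation}
The first two inequalities are immediate. The third follows from
$\ve_j\le\ve_{j-k}$ if $K=2^k$, and otherwise from
$\ve_j\delta_j\le2^{-k}\ve_{j-k}\delta_{j-k}$, which holds by (\ref{sc}).

Apply Lemma~\ref{mediants} to $S_k$ with this $K$ and with $M=M_k$. Let
$x\in F\cap X_k$ lie outside the exceptional set, and let
$\bw=(q,p):=a\bv+b\bv'$ be the resulting pair. As $1\le a+b\le K$,
(\ref{K}) gives
$$
Q_{j-2k-2}<q\le Q_{j-k}.
$$
Estimate (\ref{taylor}) applies to each of $\bv$, $\bv'$ and $\bw$. Thus
$\|L_x(\bv)\|$ and $\|L_x(\bv')\|$ are at most $3\delta_j$. By linearity
$\|L_x(\bw)\|\le3K\delta_j$, and so
$$
\|qf(p/q)\|\ \le\ 4K\delta_j\ \le\ 4\delta_{j-k}\ \le\ 4\psi_2(q).
$$
By (\ref{free}), $\bw$ is free. Moreover, by (\ref{K}),
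$$
|qx-p|\ \le\ \frac{2M_k\ve_j}{K\kappa_j}\ \le\ T\ve_{j-k}\ \le\ T\psi_1(q),
\qquad\text{where}\quad T:=\frac{2A\,2^{-k/2}}{\kappa_j}.
$$
Hence $x\in F_i(T)$ for some $i\ge1$ with $j-2k-1\le i\le j-k$. On
allowing for the exceptional set, Lemma~\ref{gaps} yields
\begin{equation}\label{key}
|F\cap X_k|\ \le\ \frac{8}{A\,2^{k/2}}
+\frac{2A\,2^{-k/2}}{\kappa_j}\sum_{i=j-2k-1}^{j-k}\sigma_i .
\end{equation}

\medskip

\noindent{\bf Step 5. \ }{\em Summation.}
Sum (\ref{key}) over $k$. The first terms on the right contribute at
most $28/A=\frac12|F|$. Since the $X_k$ cover $F$, it follows that
$$
\tfrac12|F|\,\kappa_j\ \le\
2A\sum_{k\ge0}2^{-k/2}\sum_{i=j-2k-1}^{j-k}\sigma_i\qquad(j\ge j_0).
$$
For fixed $k$, each $\sigma_i$ occurs here for at most $k+2$ values of
$j$. Therefore
$$
\tfrac12|F|\sum_{j\ge j_0}\kappa_j\ \le\
2A\sum_{k\ge0}(k+2)\,2^{-k/2}\ \sum_{i\ge1}\sigma_i\ <\ \infty .
$$
This contradicts (\ref{sc}). Hence $|F|=0$, and Theorem~\ref{t1} follows.
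\eop

\section{Proof of Theorem \ref{t2}}

Locally, and after permuting the coordinates, $\cM$ is a graph over the
first $\dim\cM$ of them. On fixing all of these but the first and using
Fubini's theorem, it suffices to treat a curve
$(x,f_2(x),\dots,f_n(x))$. As in Step 1 of \S\ref{pf1}, we may assume
that $|f_l'|,|f_l''|\le C$ on $\R$ for some $C>0$ and that $\psi<1$, and
we need only show that the compact set
$$
F:=\big\{x\in I:\text{ no }q\in\N\text{ satisfies }\|qx\|<\psi(q)
\text{ and }\|qf_l(x)\|<(C+4)\psi(q)\text{ for all }l\big\}
$$
is null. Suppose that $F\ne\emptyset$. Then Theorem M gives
$q\psi(q)^n\le1$ for all $q$. Apply Lemma~\ref{scales} to $\psi^n$ and
Lemma~\ref{gaps} with $\varphi=\psi$. As in (\ref{free}), a pair is free
if $\|qf_l(p/q)\|\le4\psi(q)$ for all $l$.

Put $\delta_j:=\psi(Q_j)\le Q_j^{-1/n}$ and $\theta:=\delta_j/\kappa_j$,
so that $Q_j\theta\delta_j^{n-1}=1$. Since
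$\theta^2\le Q_j^{-1/n}(\log Q_j)^4\delta_j$, we have $\theta\le1$ and
$C\theta^2\le\delta_j$ for all large $j$. For such $j$ and for $x\in F$,
apply Theorem M to the forms
$$
q,\qquad qx-p,\qquad qf_l(x)-f_l'(x)(qx-p)-r_l\quad(2\le l\le n)
$$
with bounds $Q_j,\theta,\delta_j,\dots,\delta_j$. By Taylor's formula we
obtain a pair with $q\le Q_j$, $|qx-p|\le\theta$ and
$\|qf_l(p/q)\|\le2\delta_j$ for all $l$. This pair is free. If
$Q_{i-1}<q\le Q_i$, then $\delta_j\le2^{-(j-i)/n}\psi(q)$ by (\ref{sc}),
and so $x\in F_i(2^{-(j-i)/n}/\kappa_j)$. Lemma~\ref{gaps} now gives
$$
|F|\,\kappa_j\ \le\ \sum_{i=1}^j2^{-(j-i)/n}\sigma_i
$$
for all large $j$. The right hand side is summable over $j$, whereas
$\sum\kappa_j=\infty$. Hence $|F|=0$.
\eop

\section{Final remarks: the scope of the method}

The argument concerns the homogeneous divergence theory for Lebesgue
measure. It does not give the counting or Hausdorff measure results that
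come with ubiquity \cite{BDV,BZ}. Nor does it reprove the convergence and
dimension theorems of \cite{BV}, which require upper bounds for the
number of rational points near a curve. For lower bounds on the
dimension without curvature, see \cite{BLVV,BLW}.

The restriction to the plane in Theorem~\ref{t1} enters at (\ref{K}). Any
decay of $\psi_1\psi_2$ is due either to $\psi_1$, which Lemma~\ref{gaps}
exploits directly, or to $\psi_2$, which makes room for mediants. In
$\R^n$ a mediant may enlarge the errors in all $n-1$ dependent
coordinates, while only one of the corresponding functions need decay.
The method therefore leaves the following question open.

\medskip

\noindent{\bf Problem\,:} Let $n\ge3$. Does the divergence half of
Theorem K hold on every $C^{(2)}$ curve in $\R^n$ whose tangent is almost
nowhere parallel to a coordinate hyperplane?

\begin{thebibliography}{99}

\bibitem{BL} D. Badziahin and J. Levesley, A note on simultaneous and
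multiplicative Diophantine approximation on planar curves,
\emph{Glasg. Math. J.} 49 (2007), 367--375.

\bibitem{B12} V. Beresnevich, Rational points near manifolds and metric
Diophantine approximation, \emph{Ann. of Math.} 175 (2012), 187--235.

\bibitem{BD} V. Beresnevich and S. Datta, Rational points near manifolds
and Khintchine theorem, arXiv:2505.01227.

\bibitem{BDY} V. Beresnevich, S. Datta and L. Yang, Weighted Diophantine
approximation on manifolds, arXiv:2602.11045.

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, Diophantine
approximation on planar curves and the distribution of rational points,
with an appendix by R.\,C. Vaughan, \emph{Ann. of Math.} 166 (2007),
367--426.

\bibitem{BLVV} V. Beresnevich, L. Lee, R.\,C. Vaughan and S. Velani,
Diophantine approximation on manifolds and lower bounds for Hausdorff
dimension, \emph{Mathematika} 63 (2017), 762--779.

\bibitem{BLW} V. Beresnevich, J. Levesley and B. Ward, A lower bound for
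the Hausdorff dimension of the set of weighted simultaneously
approximable points over manifolds, arXiv:2007.04742.

\bibitem{BV} V. Beresnevich and S. Velani, A note on simultaneous
Diophantine approximation on planar curves, \emph{Math. Ann.} 337 (2007),
769--796; arXiv:math/0503078.

\bibitem{BZ} V. Beresnevich and E. Zorin, Explicit bounds for rational
points near planar curves and metric Diophantine approximation,
\emph{Adv. Math.} 225 (2010), 3064--3087.

\bibitem{BKM} V. Bernik, D. Kleinbock and G.\,A. Margulis,
Khintchine-type theorems on manifolds: the convergence case for standard
and multiplicative versions, \emph{Internat. Math. Res. Notices} (2001),
453--486.

\bibitem{BT} A.\,S. Besicovitch and S.\,J. Taylor, On the complementary
intervals of a linear closed set of zero Lebesgue measure,
\emph{J. London Math. Soc.} 29 (1954), 449--459.

\bibitem{Ga} P. Gallagher, Metric simultaneous Diophantine approximation,
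\emph{J. London Math. Soc.} 37 (1962), 387--390.

\bibitem{Hu} J.-J. Huang, Extremal affine subspaces and
Khintchine--Jarn\'{\i}k type theorems, arXiv:2208.04255.

\bibitem{Kh} A. Khintchine, Zur metrischen Theorie der diophantischen
Approximationen, \emph{Math. Z.} 24 (1926), 706--714.

\bibitem{KW} H. Koivusalo and B. Ward, Porosity in Diophantine
approximation, arXiv:2611.00257.

\bibitem{RSS} F.\,A. Ram\'{\i}rez, D.\,S. Simmons and F. S\"uess, Rational
approximation of affine coordinate subspaces of Euclidean space,
\emph{Acta Arith.} 177 (2017), 91--100.

\bibitem{Sch64} W.\,M. Schmidt, Metrische S\"atze \"uber simultane
Approximation abh\"angiger Gr\"o{\ss}en, \emph{Monatsh. Math.} 68 (1964),
154--166.

\bibitem{Sch80} W.\,M. Schmidt, \emph{Diophantine Approximation}, Lecture
Notes in Mathematics 785, Springer, 1980.

\bibitem{Sp} V.\,G. Sprind\v{z}uk, \emph{Mahler's Problem in Metric Number
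Theory}, Translations of Mathematical Monographs 25, American
Mathematical Society, 1969.

\end{thebibliography}

\end{document}
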